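\documentclass{article}
\usepackage[margin=35mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\e}{e}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}

\title{Squares with a missing decimal digit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotic formula for the number of squares up to $x$ whose decimal expansion avoids a given digit. This number has the conjectured order of magnitude $x^{\log 9/\log 10-1/2}$. The formula extends to the values of quadratic polynomials.
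\end{abstract}

\section{Introduction and main result}

Away from its two ends, the decimal expansion of a square seems to be as random as that of any other integer. Little of this impression has been proved, especially where rare digit patterns are concerned.

As an example, take the squares that do not contain the digit $0$:
\[
1,4,9,16,25,36,49,64,81,121,144,169,196,225,256,289,324,361,441,\ldots
\]
(entry \texttt{A052041} of the OEIS~\cite{OEIS}). The pattern $34^2=1156$, $334^2=111556$, $3334^2=11115556$ shows that the sequence is infinite, but it accounts for very few terms. A $k$-digit integer has no zero with probability $(9/10)^{k-1}$, so the number of such squares with $k$ digits should grow geometrically, with limiting ratio $9/\sqrt{10}$. This prediction was recorded by D.~W.~Wilson in 2005~\cite[\texttt{A104264}]{OEIS}. Gosper had pointed out in 1998 that one should expect infinitely many $r$th powers without a zero exactly when $r\le21$; see~\cite{Weisstein}.

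Integers with a missing digit form a sparse set, whose arithmetic has received much attention. Erd\H os, Mauduit, and S\'ark\"ozy~\cite{EMS} studied its distribution in residue classes, and Dartyge and Mauduit~\cite{DM} found almost primes in it. Maynard~\cite{M19} determined the order of magnitude of the number of primes avoiding any given decimal digit, and Karwatowski~\cite{Karwatowski} extended this result to all bases $b\ge10$. Sums of two squares have been combined with digit restrictions by Pratt~\cite{Pratt} and, in large bases, by Sabuncu~\cite{Sabuncu}. A geometric relative of our question, concerning points with missing digits near manifolds, was treated by Yu~\cite{Yu}, again for large bases.

Concerning the digits of squares, a central result is the theorem of Mauduit and Rivat~\cite{MR} on the distribution of the digit sum of $n^2$ in residue classes. The sets that occur there have positive density. The result closest to our subject is due to Maynard~\cite[Theorem~1.2]{M22}, and we summarize it as follows.

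\begin{theorem*}
Let $f$ be an integer polynomial of degree $r$, and let $b>\exp(\exp(2r))$. Then the number of $n$ such that $f(n)<b^k$ and $f(n)$ avoids a given digit in base $b$ satisfies an asymptotic formula as $k\to\infty$.
\end{theorem*}

For squares this requires $b>5\cdot10^{23}$. In base ten, as far as we know, the conjectured exponent has been obtained neither as an upper nor as a lower bound. We settle the decimal problem.

Fix a digit $a_0\in\{0,\ldots,9\}$, and let $\cA$ be the set of positive integers whose decimal expansion does not contain $a_0$. For $Y=10^j$ put
\[
\cA_Y=\Bigl\{\sum_{0\le i<j}d_i10^i:d_i\in\{0,\ldots,9\}\setminus\{a_0\}\Bigr\},
\qquad \rho=\frac{\log9}{\log10},
\]
so that $\#\cA_Y=Y^\rho$. Given an integer polynomial $f$, set
\[
\fS_Y=Y^{-\rho}\,\#\bigl\{0\le n<Y:(f(n)\bmod Y)\in\cA_Y\bigr\}.
\]

\begin{theorem}\label{thm_main}
Let $f$ be a quadratic polynomial with integer coefficients and leading coefficient $A>0$. The limit $\fS=\lim_{j\to\infty}\fS_{10^j}$ exists, and there is a constant $c>0$ such that for $x\ge2$,
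\begin{equation}\label{eq_main}
\#\bigl\{n\ge1:f(n)\le x,\ f(n)\in\cA\bigr\}
=\frac{\fS}{2\sqrt A}\sum_{\substack{m\le x\\m\in\cA}}\frac1{\sqrt m}
+O\Bigl(x^{\rho-1/2}e^{-c\sqrt{\log x}}\Bigr).
\end{equation}
For $f(n)=n^2$ we have $\fS>0$. In particular, the number of squares up to $x$ without the digit $a_0$ is $\asymp x^{\rho-1/2}=x^{0.4542\ldots}$, and the number of such squares with exactly $k$ digits is asymptotic to $C(9/\sqrt{10})^k$ for some $C=C(a_0)>0$.
\end{theorem}

The bound on $b$ in Maynard's theorem was not optimized, but inserting the best known constants does not bring it down to ten. His argument weighs the $L^1$-norm of the exponential sum over $\cA_X$ against the cancellation in a Weyl sum. In base ten the former costs a factor $X^{27/77}$, while a quadratic Weyl sum of length $X^{1/2}$ typically saves only $X^{1/4}$. We get around this deficit by paying the $L^1$ price for little more than a quarter of the digits. The lower digits, almost half of the total, are removed by the Cauchy--Schwarz inequality. The top quarter hardly changes on intervals where the remaining phases are linear, and costs only its density.

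For $a_0=0$, the following counts of $k$-digit squares are listed in~\cite[\texttt{A104264}]{OEIS}:
\[
\begin{array}{r|rrrrrrrrr}
k&1&2&3&4&5&6&\cdots&24&25\\\hline
\text{count}&3&6&19&44&136&376&\cdots&54423038535&154888366195
\end{array}
\]
The last two have ratio $2.84600\ldots$, whereas $9/\sqrt{10}=2.84604\ldots$.

\begin{remarks}
We use two moment estimates from~\cite{M19}, which were obtained there with the help of a computer. All other numerical inequalities below can be checked by hand.

Apart from these two estimates, nothing in the proof of~\eqref{eq_main} is particular to base ten. It applies to every base $b\ge10$ for which Lemma~\ref{lem_moments} holds. This includes all $b\ge10^4$, since in that range~\cite[Lemma~5.1]{M22} gives the $L^1$ exponent $0.28$, and H\"older's inequality supplies the intermediate moment. For the underlying eigenvalue estimates in smaller bases, see~\cite{Karwatowski}.
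\end{remarks}

\noindent\textbf{Plan of the paper.}
Section~\ref{sec_proofs} begins with a version of the theorem for expansions of fixed length, and with three propositions that treat different parts of the circle. These are assembled in Section~\ref{sec_deriving}. Section~\ref{sec_weights} collects the Fourier estimates, and Sections~\ref{sec_major}--\ref{sec_diff} contain the proofs of the three propositions. Some questions follow in Section~\ref{sec_open}.

\begin{notation}
We write $\e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to the nearest integer. The circle $\T=\mathbb R/\mathbb Z$ is identified with $[0,1)$. A \emph{scale} is one of the numbers $1,10,100,\ldots$. Implied constants may depend on $f$, and $c>0$ may change from line to line. The relation $g\lesssim h$ means $g\ll h(\log X)^{O(1)}$, where $X$ is the main parameter introduced below.
\end{notation}

\section{Proofs}\label{sec_proofs}

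It is convenient to fix the number of digits first.

\begin{proposition}\label{prp_aux}
The limit $\fS$ exists. For every scale $X$ and all $1\le x\le X$,
\[
\#\bigl\{1\le n\le\sqrt{x/A}:f(n)\in\cA_X\bigr\}
=\frac{\fS}{2\sqrt A}\sum_{\substack{1\le m\le x\\m\in\cA_X}}\frac1{\sqrt m}
+O\Bigl(X^{\rho-1/2}e^{-c\sqrt{\log X}}\Bigr).
\]
\end{proposition}

We may assume that $X$ is large. Put $N=X^{1/2}$ and $M=\sqrt{x/A}\le N$. For a scale $Y$ and a measurable set $\cE\subseteq\T$, define
\[
F_Y(\theta)=Y^{-\rho}\sum_{m\in\cA_Y}\e(m\theta),\qquad
S(\theta)=\sum_{1\le n\le M}\e(f(n)\theta),\qquad
\Lambda(\cE)=N\int_{\cE}F_X\overline S .
\]
The number to be estimated is $X^{\rho-1/2}\Lambda(\T)$. For scales $Y,Z$ we have
\begin{equation}\label{eq_product}
|F_Y|\le1,\qquad F_{YZ}(\theta)=F_Y(\theta)F_Z(Y\theta).
\end{equation}

A \emph{$Y$-cell} is an interval $I=[h/Y,(h+1)/Y)$, where $0\le h<Y$ is an integer. We attach weights to cells, and to sets $\cS\subseteq\T$, by
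\[
\Phi(I)=\sup_I|F_Y|+\int_I|F_Y'|,\qquad
\Phi_s(\cS,Y)=\sum_{\substack{I\text{ a $Y$-cell}\\I\cap\cS\ne\emptyset}}\Phi(I)^s .
\]
Clearly $\Phi(I)\ll1$. A $YZ$-cell $J$ determines the $Y$-cell $I$ containing it and the $Z$-cell $I'=YJ\bmod1$. The map $J\mapsto(I,I')$ is a bijection, and~\eqref{eq_product} gives
\begin{equation}\label{eq_submult}
\Phi(J)\le\Phi(I)\Phi(I').
\end{equation}
Throughout the proof,
\[
\alpha=0.3507,\qquad\delta=0.0458,\qquad\kappa=\tfrac12-\alpha-\delta=0.1035 .
\]
Thus $\alpha>27/77$ and $\delta>1-\rho$. We use Maynard's moment estimates in the following form.

\begin{lemma}\label{lem_moments}
For all scales $Y$,
\[
\Phi_1(\T,Y)\ll Y^\alpha,\qquad\Phi_{1.526}(\T,Y)\ll Y^{0.1363},\qquad\Phi_2(\T,Y)\ll Y^\delta .
\]
\end{lemma}

Let $\cB(Q,\Delta)$ be the set of points of $\T$ within distance $\Delta$ of a fraction with denominator at most $Q$. Let $P_1$ and $P_2$ be the largest scales not exceeding $N^{0.9}$ and $N^{0.94}$, respectively. With a small constant $c_1>0$, to be fixed in Section~\ref{sec_major}, set
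\[
Q_*=e^{c_1\sqrt{\log X}},\qquad Q_0=N^{0.05},\qquad Y_0=N^{0.6},
\]
and
\begin{align*}
\fM&=\cB(Q_*,Q_*/X),\\
\fN&=\bigl\{\beta\in\T:\|\beta-a/q\|\le1/(q^2Y_0)\text{ for some $a\in\mathbb Z$ and }1\le q\le Q_0\bigr\},\\
\fH&=\bigl\{\theta\in\T:P_1\theta\in\fN\text{ or }P_2\theta\in\fN\bigr\}.
\end{align*}
Here $\fM$ is the usual set of major arcs. The scales $P_1,P_2$ mark the two places at which we shall cut off the lower digits of $f(n)$. Informally, $\theta\in\fH$ means that the expansion of $\theta$ has a long periodic stretch beginning near one of these places.

The proof has three parts.
\begin{enumerate}
\item ``Main term'': evaluate the contribution of $\fM$.
\item ``Thin sets'': on the rest of $\fH$, the periodic stretch reduces the $L^1$-norm of $F_X$ so much that Weyl's inequality suffices.
\item ``Differencing'': outside $\fH$, compare $f(n)$ with $f(n+rP_i)$. These values have the same lower digits, and their upper digits are almost uncorrelated.
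\end{enumerate}
The precise statements are as follows. The third is the main new ingredient.

\begin{proposition}\label{prp_major}
The limit $\fS$ exists, and
\[
\Lambda(\fM)=\frac{\fS}{2\sqrt A}\,X^{1/2-\rho}\sum_{\substack{1\le m\le x\\m\in\cA_X}}\frac1{\sqrt m}+O\bigl(Q_*^{-1/10}\bigr).
\]
\end{proposition}

\begin{proposition}\label{prp_thin}
We have $\displaystyle N\int_{\fH\setminus\fM}|F_XS|\lesssim Q_*^{-0.005}$.
\end{proposition}

\begin{proposition}\label{prp_diff}
Let $P\in\{P_1,P_2\}$, and let $H$ be the least scale with $H^2\ge X/P$. Suppose that $\cS\subseteq\T\setminus\fN$ meets each $H$-cell in a union of $O(1)$ intervals. Then
\begin{equation}\label{eq_diff}
\bigl|\Lambda(\{\theta:P\theta\in\cS\})\bigr|^2
\lesssim\frac PN(PH)^\delta\,\Phi_2(\cS,H)+\frac{X^\delta}{P^{1/2}}\,\Phi_1(\cS,H)^2+N^{-0.002}.
\end{equation}
\end{proposition}

\subsection{Deriving Theorem~\ref{thm_main} from Propositions~\ref{prp_major}--\ref{prp_diff}}\label{sec_deriving}

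If Lemma~\ref{lem_moments} is inserted directly into~\eqref{eq_diff}, the second term is too large for $P_1$ and the first is too large for $P_2$. We therefore use $P_1$ for the large Fourier coefficients and $P_2$ for the small ones. A separation by size, based on the same intermediate moment, also occurs in~\cite{M19}.

Let $H_1\asymp N^{0.55}$ and $H_2\asymp N^{0.53}$ be the two values of $H$, and consider the scale $W=P_1H_1/P_2\asymp N^{0.51}$. Let $\cL$ be the union of the $W$-cells $I$ with $\Phi(I)>N^{-0.175}$. Lemma~\ref{lem_moments} gives
\begin{align*}
\Phi_1(\cL,W)&\ll N^{0.175\cdot0.526}\,W^{0.1363}\ll N^{0.162},\\
\Phi_2(\T\setminus\cL,W)&\ll N^{-0.175\cdot0.474}\,W^{0.1363}\ll N^{-0.013}.
\end{align*}
Define
\[
\cS_1=\bigl\{\beta\in\T\setminus\fN:(P_2/P_1)\beta\in\cL\setminus\fN\bigr\},\qquad
\cS_2=\T\setminus(\cL\cup\fN),
\]
and $\cE_i=\{\theta:P_i\theta\in\cS_i\}$. Every $H_i$-cell lies in a $W$-cell, multiplication by $P_2/P_1$ maps every $H_1$-cell onto a $W$-cell, and a $W$-cell meets at most one arc of $\fN$. Hence Proposition~\ref{prp_diff} applies to both sets. By~\eqref{eq_submult} and Lemma~\ref{lem_moments},
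\begin{align*}
\Phi_1(\cS_1,H_1)&\ll N^{0.04\alpha+0.162}\ll N^{0.177},&
\Phi_2(\cS_1,H_1)&\ll N^{0.55\delta},\\
\Phi_1(\cS_2,H_2)&\ll N^{0.53\alpha}\ll N^{0.186},&
\Phi_2(\cS_2,H_2)&\ll N^{0.02\delta-0.013}.
\end{align*}
It follows that
\begin{align*}
|\Lambda(\cE_1)|^2&\lesssim N^{2\delta-0.1}+N^{2\delta-0.45+0.354}+N^{-0.002}\ll N^{-0.002},\\
|\Lambda(\cE_2)|^2&\lesssim N^{1.49\delta-0.073}+N^{2\delta-0.47+0.372}+N^{-0.002}\ll N^{-0.002}.
\end{align*}
The sets $\cE_1$ and $\cE_2$ are disjoint, and the complement $\cE_0$ of their union satisfies
\[
\fM\subseteq\{\theta:P_2\theta\in\fN\}\subseteq\cE_0\subseteq\fH .
\]
By Proposition~\ref{prp_thin}, therefore, $\Lambda(\T)=\Lambda(\fM)+O(e^{-c\sqrt{\log X}})$. Together with Proposition~\ref{prp_major}, this proves Proposition~\ref{prp_aux}.

The conditions $n\le\sqrt{x/A}$ and $1\le f(n)\le x$ are equivalent for all but $O(1)$ positive integers $n$. If $a_0\ne0$, we obtain~\eqref{eq_main} by taking for $X$ the least scale above $x$. If $a_0=0$, then $\cA$ is the disjoint union of the sets $\cA_X$ with $X\ge10$. In this case we sum Proposition~\ref{prp_aux} over the scales $10\le X\le10x$, with $\min(x,X)$ in place of $x$.

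Now let $f(n)=n^2$. One of the blocks $121$ and $449$ avoids $a_0$. An integer ending in either block is $\equiv1\bmod8$ and $\equiv\pm1\bmod5$, so it is a square modulo every power of ten. Hence $\fS\ge9^{-3}$. Finally, let $\xi=\sum_{i\ge1}\xi_i10^{-i}$, where the $\xi_i$ are independent and uniformly distributed on the nine permitted digits. The sum of $m^{-1/2}$ over the $k$-digit elements of $\cA$ is
\[
(9/\sqrt{10})^k\Bigl(\mathbb E\bigl[\xi^{-1/2}\mathbf 1_{\xi_1\ne0}\bigr]+O(10^{-k})\Bigr),
\]
and the remaining assertions follow.\qed

\subsection{Weights of cells --- proof of Lemma~\ref{lem_moments}}\label{sec_weights}

Maynard~\cite[Lemmas~10.3 and~10.4]{M19} proved that for each $a_0$, all scales $Y$, and all $B\ge1$,
\begin{gather}
\int_0^1|F_Y|\ll Y^{-50/77},\label{eq_M1}\\
\#\Bigl\{0\le a<Y:\frac1{10B}<\Bigl|F_Y\Bigl(\frac aY\Bigr)\Bigr|\le\frac1B\Bigr\}\ll B^{235/154}\,Y^{59/433}.\label{eq_M2}
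\end{gather}
As in Gallagher's proof of the large sieve~\cite{Gallagher}, we have $\Phi(I)\le Y\int_I|F_Y|+2\int_I|F_Y'|$. H\"older's inequality and Bernstein's inequality $\|F_Y'\|_s\le2\pi Y\|F_Y\|_s$ (see~\cite[Chapter~X]{Zygmund}) give
\[
\Phi_s(\T,Y)\ll Y\int_0^1|F_Y|^s\qquad(1\le s\le2).
\]
The cases $s=1$ and $s=2$ of the lemma now follow from~\eqref{eq_M1} and Parseval's identity.

Let $s=1.526>235/154$. Summing~\eqref{eq_M2} over the scales $B$ gives $\sum_a|F_Y(a/Y)|^s\ll Y^{59/433}$. With $D(\theta)=Y^{-1}\sum_{0\le m<Y}\e(m\theta)$ we have
\[
F_Y(\theta)=\sum_{0\le a<Y}F_Y(a/Y)D(\theta-a/Y).
\]
Both $\sum_a|D(\theta-a/Y)|$ and $Y\int_0^1|D|$ are $\ll\log2Y$. By H\"older's inequality,
\[
Y\int_0^1|F_Y|^s\ll(\log2Y)^sY^{59/433}\ll Y^{0.1363},
\]
as required.\qed

\medskip
We record some consequences. For real $Y\ge1$, let $\Phi_s(\cS,Y)$ refer to the largest scale not exceeding $Y$. By~\eqref{eq_submult}, for $1\le Y\le Y'$,
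\begin{equation}\label{eq_refine}
\Phi_1(\cS,Y')\ll(Y'/Y)^\alpha\,\Phi_1(\cS,Y),\qquad
\Phi_2(\cS,Y')\ll(Y'/Y)^\delta\,\Phi_2(\cS,Y).
\end{equation}
We call $\cS$ \emph{thin between $Y$ and $Y'$} if its intersection with any interval of length $1/Y$ can be covered by $O(1)$ intervals of length $1/Y'$. This property passes to subsets of $\cS$ and to subranges of $[Y,Y']$. Since weights of cells are bounded, it implies by~\eqref{eq_submult} that
\begin{equation}\label{eq_thin}
\Phi_s(\cS,Y')\ll\Phi_s(\cS,Y)\qquad(s=1,2).
\end{equation}
If $Q^2\le1/\Delta$, then $\cB(Q,\Delta)$ is thin between $Q^2$ and $1/\Delta$. We deduce that for $Q,E,Y\ge1$,
\begin{equation}\label{eq_hybrid}
\Phi_1\bigl(\cB(Q,E/Y),Y\bigr)\ll(Q^2E)^\alpha,\qquad
\Phi_2\bigl(\cB(Q,E/Y),Y\bigr)\ll(Q^2E)^\delta .
\end{equation}
(If $Q^2E>Y$, these bounds are immediate from Lemma~\ref{lem_moments}.) They are variants of the hybrid estimates in~\cite{M19,M22}.

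The following standard estimate will be used twice.

\begin{lemma}\label{lem_dioph}
Let $L,T\ge1$ and $\theta=a/q+\eta$, where $(a,q)=1$, $q\le2L$, and $|\eta|\le1/(2qL)$. Then
\[
\sum_{1\le r\le L}\min\bigl(T,\|r\theta\|^{-1}\bigr)\ll\Bigl(L+\frac{LT}{q(1+LT|\eta|)}\Bigr)\log2L .
\]
\end{lemma}

\begin{proof}
If $q\nmid r$, then $\|r\theta\|\ge\frac12\|ra/q\|$, and these $r$ contribute $\ll(L/q+1)q\log2q$. If $q\mid r$, then $\|r\theta\|=r|\eta|$. These $r$ contribute at most $LT/q$, and also $\ll(q|\eta|)^{-1}\log2L$.
\end{proof}

By Dirichlet's theorem, every $\theta$ has a representation of this kind.

\subsection{The main term --- proof of Proposition~\ref{prp_major}}\label{sec_major}

Call a fraction $\xi\in\T$ \emph{decimal} if its reduced denominator $q(\xi)$ divides some scale. In this case $F_Y(\xi)$ has the same value $F_\infty(\xi)$ for all scales $Y$ divisible by $q(\xi)$. We have $|F_\infty(\xi)|\le|F_Y(\xi)|$ for every scale $Y$. Taking $Y\asymp q$ in Lemma~\ref{lem_moments}, we find
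\[
\sum_{q(\xi)=q}|F_\infty(\xi)|\ll q^\alpha .
\]
For $q=q(\xi)$, the Gauss sum $g(\xi)=q^{-1}\sum_{n\bmod q}\e(f(n)\xi)$ is $\ll q^{-1/2}$. By orthogonality,
\[
\fS_Y=\sum_{q(\xi)\mid Y}F_\infty(\xi)\overline{g(\xi)}.
\]
Only denominators $2^i5^j$ occur, and $\alpha-\frac12<-\frac1{10}$. The sum over all decimal fractions therefore converges absolutely, its value is $\fS=\lim\fS_Y$, and the terms with $q(\xi)>Q_*$ contribute $O(Q_*^{-1/10})$.

The arcs of $\fM$ are disjoint and have total length $\ll Q_*^3/X$. By~\cite[Lemma~10.1]{M19} (see also~\cite[Lemma~5.4]{M22}) there is $c_0>0$ such that
\[
F_X(\xi+\eta)\ll\exp\bigl(-c_0\log X/\log q(\xi)\bigr)
\]
whenever the fraction $\xi$ is not decimal, $q(\xi)<X^{1/3}$, and $|\eta|<X^{-2/3}/2$. We choose $c_1=\sqrt{c_0}/2$. Then the arcs around such fractions contribute $O(1/Q_*)$ to $\Lambda(\fM)$.

Let now $\xi$ be decimal, $q(\xi)\le Q_*$, and $|\eta|\le Q_*/X$. The largest scale $Y\le N$ is divisible by $q(\xi)$. From~\eqref{eq_product} and $F_Y'\ll Y$ we obtain
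\[
F_X(\xi+\eta)=F_Y(\xi+\eta)F_{X/Y}(Y\eta)=F_\infty(\xi)F_X(\eta)+O(Q_*/N).
\]
Split $S$ into residue classes modulo $q(\xi)$, and compare each part with $\int_0^M\e(A\eta u^2)\,du$. After the substitution $m=Au^2$, this gives
\[
S(\xi+\eta)=g(\xi)v(\eta)+O(Q_*^2),\qquad\text{where}\quad
v(\eta)=\frac1{2\sqrt A}\sum_{1\le m\le x}\frac{\e(m\eta)}{\sqrt m}.
\]
Consequently,
\[
\Lambda(\fM)=\bigl(\fS+O(Q_*^{-1/10})\bigr)\,N\int_{\|\eta\|\le Q_*/X}F_X(\eta)\overline{v(\eta)}\,d\eta+O(1/Q_*).
\]
Partial summation shows that $v(\eta)\ll\min(N,\|\eta\|^{-1/2})$, and~\eqref{eq_hybrid} gives $X\int_{\|\eta\|\le E/X}|F_X|\ll E^\alpha$ for $E\ge1$. By dyadic summation, $N\int_\T|F_Xv|\ll1$, and the range $\|\eta\|>Q_*/X$ contributes $O(Q_*^{\alpha-1/2})$. We may thus extend the integral to $\T$, where it is evaluated by orthogonality.\qed

\subsection{Thin sets of frequencies --- proof of Proposition~\ref{prp_thin}}\label{sec_thin}

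The factor $Q^{2\alpha}$ in~\eqref{eq_hybrid} exceeds the saving $Q^{1/2}$ from a Gauss sum. The next lemma improves on it by reading off a fraction from two different blocks of its digits. This device comes from Maynard's hybrid bounds~\cite[Section~10]{M19}.

\begin{lemma}\label{lem_farey}
For $Q,Y\ge1$,
\[
\Phi_1\bigl(\cB(Q,1/Y),Y\bigr)\ll(\log2Q)^2\bigl(Q^{0.47}+Q^{4\alpha-2\delta}Y^{\delta-\alpha}\bigr).
\]
\end{lemma}

\begin{proof}
For $Y<Q^2$ this follows from Lemma~\ref{lem_moments}, so let $Y\ge Q^2$. Fix one of the $O((\log2Q)^2)$ integers $d=2^i5^j\le Q$, and put $Q_1=Q/d$ and $T=dQ_1^2\le Q^2$. Let $\cS$ be the set of points within $1/Y$ of a fraction
\[
\xi=\frac ud+\frac v{q},\qquad q\le Q_1,\quad(q,10)=1 .
\]
These sets $\cS$ cover $\cB(Q,1/Y)$. Distinct fractions $\xi$ are at least $1/T$ apart, so~\eqref{eq_thin} gives $\Phi_1(\cS,Y)\ll T^\alpha$. If $d\ge Q^{2/3}$, this is $\ll Q^{4\alpha/3}\le Q^{0.47}$.

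Suppose that $d<Q^{2/3}$, and put $Z=\min(Q_1^2,Y/T)$. Let $Y_1,Y_2,Y_3$ be the largest scales not exceeding $dZ$, $Q_1^2/Z$, and $Z$, respectively. Then $Y_1Y_2Y_3\le Y$. For a cell $I$ counted in $\Phi_1(\cS,Y)$, let $I_1,I_2,I_3$ be the cells of these three scales that contain $I$, $Y_1I$, and $Y_1Y_2I$ modulo $1$. By~\eqref{eq_submult},
\[
\Phi(I)\ll\Phi(I_1)\Phi(I_2)\Phi(I_3).
\]
Each pair $(I_1,I_2)$ arises from $O(1)$ cells $I$, because $Y_1Y_2\asymp T$.

Each pair $(I_2,I_3)$ arises from $O(d)$ cells $I$. Indeed, it confines $Y_1\xi$ to an interval of length $\ll1/(Y_2Y_3)+Y_1/Y\ll Q_1^{-2}$. For each $u\bmod d$ this leaves $O(1)$ possibilities for $Y_1v/q\bmod1$, and each of them determines $v/q\bmod1$, since $(q,10)=1$.

By the Cauchy--Schwarz inequality and Lemma~\ref{lem_moments},
\[
\Phi_1(\cS,Y)^2\ll\sum_I\Phi(I_1)^2\Phi(I_2)\cdot\sum_I\Phi(I_2)\Phi(I_3)^2\ll d\,Y_1^\delta Y_2^{2\alpha}Y_3^\delta .
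\]
Hence $\Phi_1(\cS,Y)\ll d^{(1+\delta)/2}Q_1^{2\alpha}Z^{\delta-\alpha}$. If $Z=Q_1^2$, this bound equals $d^{(1-3\delta)/2}Q^{2\delta}\le Q^{1/3+\delta}$. Otherwise $Z\ge Y/Q^2$, and since $(1+\delta)/2<2\alpha$, the bound is at most $Q^{2\alpha}(Y/Q^2)^{\delta-\alpha}$.
\end{proof}

Write each $\theta$ as $a/q+\eta$ according to Lemma~\ref{lem_dioph}, with $L=2AN$. Choose powers of two $Q,E$ such that $Q/2<q\le Q$ and $E/2<1+X|\eta|\le E$. Then $QE\ll N$, and $QE>Q_*$ if $\theta\notin\fM$. Weyl differencing and Lemma~\ref{lem_dioph} give
\[
|S(\theta)|^2\ll N+\sum_{1\le r\le2AN}\min\bigl(N,\|r\theta\|^{-1}\bigr)\lesssim\frac{N^2}{QE}.
\]
There are $\lesssim1$ pairs $(Q,E)$, and $X\int_\cS|F_X|\le\Phi_1(\cS,X)$ for every measurable $\cS$. It therefore suffices to prove that
\begin{equation}\label{eq_thin_goal}
(QE)^{-1/2}\,\Phi_1(\cS,X)\lesssim(QE)^{-0.005}\qquad\text{for }\cS=\fH\cap\cB(Q,E/X).
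\end{equation}
Write $Q=N^u$ and $E=N^v$, and note that $1-2\alpha=0.2986$.

Suppose first that $u+0.2986v\le0.74$. Apply Lemma~\ref{lem_farey} with $Y=X/E$, and then~\eqref{eq_refine}. The left side of~\eqref{eq_thin_goal} is
\[
\lesssim(QE)^{-0.03}+N^{0.8112u+0.1556v-0.6098}.
\]
The last exponent is at most $0.8112\cdot0.74-0.6098<-0.009$. As $QE\ll N$, this gives~\eqref{eq_thin_goal}.

Now suppose that $u+0.2986v>0.74$. The set $\fH$ is covered by the $O(\log N)$ sets
\[
\fH'=\bigl\{\theta:P\theta\in\cB\bigl(Q_1,4/(Q_1^2Y_0)\bigr)\bigr\},
\]
where $P\in\{P_1,P_2\}$ and $Q_1\le2Q_0$ is a power of two. Put $N^y=PQ_1^2\ll N^{1.04}$. Then $\cS\cap\fH'$ is thin between $N^y$ and $N^{y+0.6}$. It is also thin between $N^{2u}$ and $N^{2-v}$, if this range is not empty. The part of $[0,2]$ outside $[y,y+0.6]\cup[2u,2-v]$ has length at most $\max(y,2u-0.6)+v$. We pass from scale $1$ to scale $X$, using~\eqref{eq_thin} in the thin ranges and~\eqref{eq_refine} elsewhere, and obtain
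\[
\Phi_1(\cS\cap\fH',X)\ll\bigl(N^{1.04}+Q^2N^{-0.6}\bigr)^\alpha E^\alpha .
\]
Since $Q\ll N$, the left side of~\eqref{eq_thin_goal} is
\[
\lesssim N^{1.04\alpha-(u+0.2986v)/2}+Q^{2\alpha-1/2}N^{-0.6\alpha}
\ll N^{1.04\alpha-0.37}+N^{1.4\alpha-0.5}\ll N^{-0.005}.
\]
This completes the proof.\qed

\subsection{Differencing --- proof of Proposition~\ref{prp_diff}}\label{sec_diff}

Put $V=N/P$ and $R=X/P$, so that
\[
R=NV=PV^2,\qquad H\asymp R^{1/2},\qquad H/V\ge P^{1/2}.
\]
In this section $\cS$ is regarded as a subset of the real interval $[0,1)$, and we abbreviate $\Lambda=\Lambda(\{\theta:P\theta\in\cS\})$.

\paragraph{Removing the lower digits.}
Shifts by multiples of a power of the base were used for this purpose by Mauduit and Rivat~\cite{MR}. For a continuously differentiable function $w$ on $[0,1]$, an interval $I\subseteq[0,1)$, and real $z$, let
\[
G_I(z;w)=R\int_{\cS\cap I}w(\beta)F_R(\beta)\e(-\beta z)\,d\beta .
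\]
We omit the index if $I=[0,1)$. Substitute $\theta=(j+\beta)/P$ in the definition of $\Lambda$, where $0\le j<P$ and $\beta\in\cS$. We have $F_X(\theta)=F_P(\theta)F_R(\beta)$, and summation over $j$ gives
\[
\Lambda=\frac{P^{1-\rho}}N\sum_{\substack{1\le n\le M\\(f(n)\bmod P)\in\cA_P}}G\bigl(\lfloor f(n)/P\rfloor;1\bigr).
\]
Here $n$ runs through $\fS_PP^\rho$ residue classes modulo $P$, and $\fS_P\ll1$ by Proposition~\ref{prp_major}. The fractional part of $f(n)/P$ is constant on each class. The Cauchy--Schwarz inequality yields
\[
|\Lambda|^2\ll\frac{P^\delta}{NV}\sum_{y\bmod P}\ \sup_{0\le s\le1}\Biggl|\sum_{\substack{1\le n\le M\\n\equiv y\bmod P}}G\bigl(f(n)/P-s;1\bigr)\Biggr|^2 .
\]
We remove the supremum by the inequality $\sup_{[0,1]}|h|^2\ll\int_0^1(|h|^2+|h'|^2)$. This introduces the weights $w(\beta)=\e(s\beta)$ and $w(\beta)=2\pi i\beta\e(s\beta)$. Expanding the square, we find that for some $w$ with $w,w'\ll1$,
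\begin{equation}\label{eq_vdC}
|\Lambda|^2\ll\frac{P^\delta}V\sum_{0\le r<V}|\Gamma_r|,
\end{equation}
where $\Gamma_r=\Gamma_r([0,1),[0,1))$ and
\[
\Gamma_r(I,I')=\frac1N\sum_{1\le n\le M-rP}G_I\Bigl(\frac{f(n)}P;w\Bigr)\overline{G_{I'}\Bigl(\frac{f(n+rP)}P;w\Bigr)} .
\]
We fix this $w$ from now on.

\paragraph{A pair of cells.}
In the following lemma the top digits contribute the factor $(R/K)^{2\delta}$. Expanding them in a Fourier series would give $(R/K)^{2\alpha}$ instead.

\begin{lemma}\label{lem_pair}
Let $0\le r<V$, and let $K$ be a scale with $H\le K\le R$. Let $J,J'$ be $K$-cells whose left endpoints satisfy $|\beta-\beta'|\ll R/K^2$. Then
\[
|\Gamma_r(J,J')|\lesssim(R/K)^{2\delta}\,\Phi(J)\Phi(J')\,\Omega,
\]
where, with $U=K/V$,
\[
\Omega=\frac1N\sum_{0\le i<N/U}\min\Bigl(U,\Bigl\|\frac{(\beta'-\beta)f'(iU)}P+2Ar\beta'\Bigr\|^{-1}\Bigr).
\]
We always have $\Omega\ll1$, and for $\beta\ne\beta'$,
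\begin{equation}\label{eq_Omega}
\Omega\lesssim\frac1K\Bigl(V+\frac1{|\beta-\beta'|}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Note that $1\le U\le N$, so that $\Omega\ll1$. Put $Z=R/K$. By~\eqref{eq_product}, we have $G_J(z;w)=\e(-\beta z)\gamma_J(z/K)$, where
\[
\gamma_J(\tau)=\int_{\mathcal T}w(\beta+t/K)F_K(\beta+t/K)\cdot ZF_Z(t)\e(-t\tau)\,dt
\]
and $\mathcal T\subseteq[0,1]$ is a union of $O(1)$ intervals. For $0\le t_1\le t_2\le1$ and all real $\tau$,
\[
\Bigl|\int_{t_1}^{t_2}ZF_Z(t)\e(-t\tau)\,dt\Bigr|
\le Z^{1-\rho}\sum_{0\le m<Z}\min\bigl(1,|m-\tau|^{-1}\bigr)\lesssim Z^\delta .
\]
The function $t\mapsto w(\beta+t/K)F_K(\beta+t/K)$ has supremum and total variation $\ll\Phi(J)$ on $[0,1]$, and so has its product with $t$. Integration by parts gives
\begin{equation}\label{eq_packet}
|\gamma_J(\tau)|+|\gamma_J'(\tau)|\lesssim Z^\delta\Phi(J).
\end{equation}

The summand in $\Gamma_r(J,J')$ equals
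\[
\gamma_J\Bigl(\frac{f(n)}{PK}\Bigr)\overline{\gamma_{J'}\Bigl(\frac{f(n+rP)}{PK}\Bigr)}\,\e(\psi(n)),
\qquad\psi(n)=\frac{\beta'f(n+rP)-\beta f(n)}P .
\]
The arguments of $\gamma_J$ and $\gamma_{J'}$ have derivative $\ll N/(PK)=1/U$ with respect to $n$. Moreover,
\[
\psi'(n)=\frac{(\beta'-\beta)f'(n)}P+2Ar\beta',\qquad
\lambda:=\psi''=\frac{2A(\beta'-\beta)}P\ll\frac R{PK^2}=\frac1{U^2}.
\]
On the interval $(iU,(i+1)U]$, the summand is therefore $\e(\psi'(iU)n)$ times a function whose supremum and total variation are $\lesssim Z^{2\delta}\Phi(J)\Phi(J')$, by~\eqref{eq_packet}. Partial summation on each of these intervals proves the first assertion.

If $\beta\ne\beta'$, the numbers $\psi'(iU)$ form an arithmetic progression with step $\sigma=|\lambda|U\ll1/U$. It splits into $\ll1+|\lambda|N$ blocks, each contained in a unit interval. Each block contributes $\ll U+\sigma^{-1}\log X\lesssim\sigma^{-1}$ to $N\Omega$. Hence $\Omega\lesssim1/(N\sigma)+1/U$. This is~\eqref{eq_Omega}, since $N\sigma=2AK|\beta-\beta'|$.
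\end{proof}

\paragraph{Summing over pairs.}
The closer two frequencies are, the finer the cells we may use. We organize this by a Whitney decomposition, as in bilinear restriction theory~\cite{TVV}. Call two cells of the same scale \emph{neighbours} if their closures in $\mathbb R$ intersect, and let $Y_1$ be the least scale with $Y_1\ge V$. The square $[0,1)^2$ is the disjoint union of the products $I\times I'$ of the following kinds:
\begin{enumerate}
\item[(i)] $I,I'$ are $Y_1$-cells that are not neighbours;
\item[(ii)] $I,I'$ are $Y$-cells, with $Y_1<Y\le R$, that are not neighbours but lie in neighbouring $Y/10$-cells;
\item[(iii)] $I,I'$ are neighbouring $Y$-cells, with $Y=R$.
\end{enumerate}

For (i) we subdivide into $H$-cells and apply Lemma~\ref{lem_pair} with $K=H$. Here $1/V\ll|\beta-\beta'|\le1\ll R/H^2$, and so $\Omega\lesssim V/H\le P^{-1/2}$. These pairs contribute $\lesssim R^\delta P^{-1/2}\Phi_1(\cS,H)^2$ to $\Gamma_r$.

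For (ii) and (iii), let $K$ be the least scale with $K^2\ge RY$, and subdivide into $K$-cells. We have $\max(H,Y)\le K\le R$ and $|\beta-\beta'|\ll1/Y\ll R/K^2$, so Lemma~\ref{lem_pair} applies. It gives $\Omega\lesssim Y/K$: in case (ii) this follows from~\eqref{eq_Omega}, and in case (iii) from $K=Y$.

Let $\beta^*$ be any point of $I\cup I'$. The expression inside $\|\cdot\|$ in the definition of $\Omega$ equals $2Ar\beta^*+O(V/Y)$. If $\|2Ar\beta^*\|$ exceeds a sufficiently large multiple of $V/Y$, it follows that $\Omega\ll V/(K\|2Ar\beta^*\|)$. In all cases, therefore,
\[
\Omega\lesssim\frac YK\,\omega_{r,Y}(\beta^*),\qquad\text{where}\quad
\omega_{r,Y}(\beta)=\min\Bigl(1,\frac V{Y\|2Ar\beta\|}\Bigr).
\]
By~\eqref{eq_submult}, the weights of the $K$-cells in $I$ sum to $\ll\Phi(I)(K/Y)^\alpha$. Since $R/K\asymp K/Y\asymp(R/Y)^{1/2}$, we arrive at
\[
|\Gamma_r(I,I')|\lesssim(Y/R)^\kappa\,\Phi(I)\Phi(I')\,\omega_{r,Y}(\beta^*).
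\]

Only cells meeting $\cS$ contribute. In each such cell $I$ choose a point $\beta_I\in\cS\cap I$. We use $\Phi(I)\Phi(I')\le\Phi(I)^2+\Phi(I')^2$, with $\beta^*=\beta_I$ for the first term and $\beta^*=\beta_{I'}$ for the second. Every cell belongs to $O(1)$ pairs of kinds (ii) and (iii). Hence
\begin{equation}\label{eq_Gamma}
|\Gamma_r|\lesssim\frac{R^\delta}{P^{1/2}}\Phi_1(\cS,H)^2
+\sum_{V\le Y\le R}\Bigl(\frac YR\Bigr)^\kappa\sum_I\Phi(I)^2\,\omega_{r,Y}(\beta_I),
\end{equation}
where $Y$ runs over scales and $I$ over the $Y$-cells meeting $\cS$. Inserted into~\eqref{eq_vdC}, the first term gives the second term of~\eqref{eq_diff}. It remains to treat each of the $O(\log X)$ scales $Y$.

\paragraph{The shift $r=0$.}
The term of scale $Y$ in~\eqref{eq_Gamma} is $(Y/R)^\kappa\Phi_2(\cS,Y)$. For $Y\le H$ this is $\ll H^{\delta-\kappa}\le1$. For $Y\ge H$ it is $\ll H^\delta\Phi_2(\cS,H)$, by~\eqref{eq_refine} and $R/H\le H$. The contribution to~\eqref{eq_vdC} is thus
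\begin{equation}\label{eq_zero}
\lesssim\frac{(PH)^\delta}V\,\Phi_2(\cS,H)+\frac{P^\delta}V .
\end{equation}

\paragraph{The shifts $r\ge1$.}
Write $\beta_I=a/q+\eta$ as in Lemma~\ref{lem_dioph}, with $L=2AV$. Taking $T=Y/V$ in that lemma, we obtain
\begin{equation}\label{eq_average}
\frac1V\sum_{1\le r<V}\omega_{r,Y}(\beta_I)\lesssim\frac VY+\frac1{q(1+Y|\eta|)}.
\end{equation}
We multiply by $(Y/R)^\kappa\Phi(I)^2$ and sum over $I$. Since $Y\ge V$, the first term of~\eqref{eq_average} contributes
\[
\ll(Y/R)^\kappa VY^{\delta-1}\le V^\delta N^{-\kappa}.
\]
For the second term, group the cells according to the powers of two $Q,E$ with $Q/2<q\le Q$ and $E/2<1+Y|\eta|\le E$. There are $\lesssim1$ groups, and by~\eqref{eq_hybrid} each contributes
\begin{equation}\label{eq_group}
\ll\Bigl(\frac YR\Bigr)^\kappa\frac{(Q^2E)^\delta}{QE}.
\end{equation}
Since $\beta_I\notin\fN$, a nonempty group satisfies $Q>Q_0$ or $Q^2E>Y/Y_0$. In the first case~\eqref{eq_group} is at most $Q_0^{2\delta-1}$. In the second case it is at most
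\[
(Y/R)^\kappa(Q^2E)^{\delta-1/2}\le(Y/R)^\kappa(Q^2E)^{-\kappa}\le(Y_0/R)^\kappa .
\]

Together with~\eqref{eq_zero}, this proves~\eqref{eq_diff} with its last term replaced by
\[
P^\delta\bigl(V^{-1}+V^\delta N^{-\kappa}+Q_0^{2\delta-1}+(Y_0/R)^\kappa\bigr).
\]
We have $N^{0.06}\le V\ll N^{0.1}$ and $R\ge N^{1.06}$. The four terms in parentheses are therefore $\ll N^{-0.06}$, $N^{-0.098}$, $N^{-0.0454}$, and $N^{-0.047}$, respectively, while $P^\delta\le N^{0.0431}$. The whole expression is $\ll N^{-0.002}$. Proposition~\ref{prp_diff} follows, and with it Theorem~\ref{thm_main}.\qed

\section{Open problems}\label{sec_open}

\begin{enumerate}
\item Prove the analogue of Theorem~\ref{thm_main} in the bases $3\le b\le9$, or for two missing decimal digits.
\item Show that the number of cubes up to $x$ avoiding a given decimal digit is $\asymp x^{\rho-2/3}$. Gosper's heuristic suggests the order $x^{\rho-1+1/r}$ for $r$th powers whenever $r\le21$.
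\item Prove that there are infinitely many primes $p$ such that $p^2$ avoids a given decimal digit.
\item Decide whether the error term in~\eqref{eq_main} can be improved by a power of $x$.
\end{enumerate}

\end{document}
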